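\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\ttt}{\mathbf{t}}
\newcommand{\init}{{\tt init}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tor}{Tor}

\begin{document}

\title{Gr\"obner geometry of Schubert polynomials is universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pipe dreams and bumpless pipe dreams describe Gr\"obner degenerations of matrix Schubert varieties for two special kinds of term order. We show that, as the term order varies, these degenerations are universal. Almost every Schubert determinantal ideal in $n\times n$ variables reproduces every initial ideal of every ideal whose generators can be computed in $n/31$ arithmetic steps. Hence almost all Schubert determinantal ideals have reverse lexicographic Gr\"obner bases of doubly exponential degree. For each fixed $t\geq 4$, the universal Gr\"obner basis of the $t\times t$ minors of a generic $n\times n$ matrix has degree $2^{2^{\Theta(n)}}$. Every Schubert structure constant, in every Lie type, is the multiplicity of one coordinate subspace in a degeneration of the $4\times 4$ minors of a matrix of polynomial size.
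\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

The Schubert polynomials of A.~Lascoux and M.-P.~Sch\"utzenberger \cite{LS} represent the Schubert classes of the complex flag variety. The polynomial $\mathfrak S_w$ is also the equivariant class of the \emph{matrix Schubert variety} $X_w$ of W.~Fulton \cite{Fulton}. Such classes do not change under Gr\"obner degeneration. Each term order therefore gives a positive formula for $\mathfrak S_w$, summing over the components of the limit.

Two families of these formulas are well understood. For antidiagonal term orders, A.~Knutson and E.~Miller \cite{KM} proved that the defining minors of the ideal $I_w$ of $X_w$ are a Gr\"obner basis and that the components are indexed by pipe dreams. For diagonal term orders, Z.~Hamaker, O.~Pechenik, and A.~Weigandt \cite{HPW}, extending \cite{KMY}, conjectured that the components are indexed by bumpless pipe dreams. P.~Klein and Weigandt \cite{KW} proved this for a family of diagonal orders, and Klein \cite{Klein} determined when the generators proposed in \cite{HPW} are a diagonal Gr\"obner basis. As A.~Stelzer and A.~Yong \cite{SY} emphasize, every other term order gives a further alternative to pipe dreams. One would like a theory that covers all of them.

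For classical determinantal ideals, this is the old problem of finding a \emph{universal} Gr\"obner basis. The maximal minors of a generic matrix form one, by work of B.~Sturmfels, A.~Zelevinsky, and D.~Bernstein \cite{SZ,BZ}. This remains true when some entries are set to zero \cite{Boocher,CDG}. For the $2\times 2$ minors of an $n\times n$ matrix, a universal Gr\"obner basis is indexed by cycles and has degree at most $n$ \cite{Sturmfels}. Recently, D.~Huang and M.~Larson \cite{HL} found universal Gr\"obner bases for a special class of Schubert determinantal ideals. For minors of intermediate size, we know of no earlier description, nor of any determination of the degrees that are needed.

We show that these degrees are doubly exponential.

\begin{theorem}
\label{t:degree}
\leavevmode
\begin{enumerate}
\item There is a constant $c>0$ with the following property. For all but $o(n!)$ permutations $w\in S_n$, there is a graded reverse lexicographic order for which every Gr\"obner basis of $I_w$ has an element of degree at least $2^{2^{cn}}$.
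\item Fix $t\geq 4$. The largest degree in a reduced Gr\"obner basis of the $t\times t$ minors of a generic $n\times n$ matrix, over all term orders, is $2^{2^{\Theta(n)}}$. A graded reverse lexicographic order attains this rate.
\end{enumerate}
\end{theorem}

Doubly exponential growth is known for the ideals that E.~Mayr and A.~Meyer \cite{MM} built to simulate computations. Theorem~\ref{t:degree} finds it in prime Cohen--Macaulay ideals, written in their usual coordinates, whose generators are already a Gr\"obner basis for another order.

The cause is a universality property. We measure a list of polynomials by the length of a \emph{program} that computes it with subtractions and multiplications. We measure a permutation by the size of its largest \emph{window}, which is a certain rectangular subset of its Rothe diagram. Both terms are defined below. Almost every $w\in S_n$ has a window of size at least $n/10$. Our main result is the following.

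\begin{theorem}
\label{t:main}
Let $f_1,\dots,f_k\in\ZZ[\ttt,\xx]$ be computed by a program of length $s$. Let $J$ be the ideal that they generate in $\CC(\ttt)[\xx]$, and let $<$ be a term order in the variables $\xx$. Let $m\geq 3s+6$. Suppose that either
\begin{enumerate}
\item[(a)] $I=I_w$, where $w$ has a window of size $m$, or
\item[(b)] $I$ is the ideal of $4\times 4$ minors of a generic $m\times m$ matrix.
\end{enumerate}
Then there are a partition $\cN\sqcup\cG\sqcup\cY\sqcup\xx$ of the matrix variables and a term order $\prec$ such that
\[
\init_\prec(I)\big|_{\cN=0,\ \cG=1}=\langle\cY\rangle+\init_<(J).
\]
In case {\rm(b)}, if $J$ has height $k$ or is the unit ideal, then moreover
\[
\init_\prec(I)\big|_{\cG=1}=\langle\cY\rangle+\init_<(J).
\]
\end{theorem}

The list $\ttt$ of parameters may be empty. Setting $\cG=1$ in a monomial ideal amounts to localizing it. So the last assertion says that every Gr\"obner degeneration of a complete intersection defined over $\mathbb Q$ appears, up to a smooth factor, as an open subscheme of a degeneration of the matrices of rank at most $3$. Multiplicities and embedded components are preserved.

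This has a consequence for Schubert calculus. Write $c_{u,v}^w$ for the structure constants of $H^\star(G/B)$ in the Schubert basis.

\begin{theorem}
\label{t:LR}
Given a finite root system and Weyl group elements $u,v,w$ with $\ell(u)+\ell(v)=\ell(w)$, one can construct, in time polynomial in the rank, an integer $m$, a term order $\prec$, and a set $D\subseteq[m]\times[m]$ with the following property. In the $\prec$-degeneration of the variety of $m\times m$ matrices of rank at most $3$, the subspace $\{z_{ij}=0:(i,j)\in D\}$ has multiplicity $c_{u,v}^w$.
\end{theorem}

R.~Hodges and H.~Yin \cite{HY} recently gave a rule for the type~A constants that counts objects checkable in polynomial time. By Theorem~\ref{t:LR}, a rule of that kind for the components of all degenerations of the $4\times4$ minors would give one for Schubert calculus in every Lie type.

We note two limits of these results. We do not obtain such a rule outside type~A. Also, our construction does not produce diagonal term orders, so it does not settle the complexity of the diagonal Gr\"obner bases sought in \cite{HPW}.

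The proof uses two known ideas. The first is K.~von Staudt's encoding of arithmetic by points and lines, which underlies the universality theorems of N.~Mn\"ev \cite{Mnev} and R.~Vakil \cite{Vakil} (see \cite{BV} for intersections of Schubert varieties). The second is the observation of D.~Bayer and M.~Stillman \cite{BS:criterion} that reverse lexicographic degeneration commutes with setting the last variables to zero. Our contribution is to place the first inside the initial ideals of the generic ideal by means of the second. For this we need a form of von Staudt's construction that is exact on the level of schemes and has no degenerate solutions.

\medskip
\noindent\textbf{Organization:}
Section~\ref{s:background} fixes notation and states the results that we cite. Section~\ref{s:slice} relates initial ideals to coordinate slices. In Section~\ref{s:window}, we find the $4\times4$ minors as a slice of almost every Schubert determinantal ideal. In Section~\ref{s:staudt}, we find an arbitrary ideal as a slice of the $4\times4$ minors. Section~\ref{s:proof} proves the three theorems and an unconditional lower bound on space complexity. Section~\ref{s:future} lists open problems.

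\section{Background}
\label{s:background}

\subsection{Matrix Schubert varieties}
Write $[n]=\{1,\dots,n\}$. The {\bf dots} of $w\in S_n$ are the cells $(i,w(i))$, and $r_w(i,j)$ is the number of dots in $[i]\times[j]$. Let $Z=(z_{ij})$ be a generic $n\times n$ matrix. For any matrix $M$, let $I_t(M)$ be the ideal of its $t\times t$ minors. The {\bf Schubert determinantal ideal} of $w$ is
\[
I_w=\sum_{i,j\in[n]} I_{r_w(i,j)+1}\big(Z_{[i],[j]}\big)\subseteq\CC[Z].
\]
The ring $\CC[Z]/I_t(Z)$ is a Cohen--Macaulay domain of dimension $(t-1)(2n-t+1)$ \cite{HE}.

\subsection{Gr\"obner bases}
We write $\init_\prec(I)$ for the initial ideal of $I$. Monomial ideals over different fields are identified when they have the same generators. If $\mathcal A$ and $\mathcal B$ are sets of variables, a {\bf block order} $\mathcal A\gg\mathcal B$ compares the $\mathcal A$-parts of two monomials first and uses their $\mathcal B$-parts to break ties.

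We use two standard facts about a homogeneous ideal $I$ \cite[Proposition~15.12 and Theorem~15.10]{Eisenbud}.
\begin{enumerate}
\item[(G1)] If $\prec$ is graded reverse lexicographic with smallest variable $z$, then $\init_\prec(I|_{z=0})=\init_\prec(I)|_{z=0}$.
\item[(G2)] If $I$ has a homogeneous Gr\"obner basis of degree at most $d$, then the syzygies of that basis are generated by vectors with entries of degree at most $2d$.
\end{enumerate}

We also need one lower bound and one upper bound.

\begin{theorem}[{\cite{MM,BS:syzygies}}]
\label{t:MM}
There is a constant $C$ such that, for each $r\geq1$, there is a homogeneous ideal $J_r\subset\CC[\xx]$ in at most $Cr$ variables with the following properties. It is generated by at most $Cr$ monomials and differences of two monomials, all of degree at most $C$. The space $\Tor_2^{\CC[\xx]}(\CC[\xx]/J_r,\CC)$ is nonzero in some degree at least $2^{2^{r-1}}$.
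\end{theorem}

\begin{theorem}[{\cite{MR}}]
\label{t:MR}
Let $I$ be a homogeneous ideal of dimension $\delta\geq1$ in $\nu$ variables, generated in degree at most $d$, where $d\geq2$. For every term order, the reduced Gr\"obner basis of $I$ has degree at most $d^{\,\nu 2^{O(\delta)}}$.
\end{theorem}

\subsection{Programs}
Let $\xx=(x_1,\dots,x_p)$ be variables and let $\ttt$ be a list of parameters. A {\bf program} of {\bf length} $s$ is a sequence $v_0=1,v_1,\dots,v_s$ in $\ZZ[\ttt,\xx]$. Each step $v_i$ with $i\geq1$ either introduces a variable or a parameter, or has the form $v_j-v_l$ or $v_jv_l$ with $j,l<i$. Each variable and each parameter is introduced exactly once. The program {\bf computes} $f_1,\dots,f_k$ if these are the values of $k$ distinct steps, called the {\bf outputs}.

\section{Coordinate slices}
\label{s:slice}

Let $R$ be a polynomial ring over $\CC$ whose variables are partitioned as $\cN\sqcup\cU\sqcup\cG$. We call these variables {\bf null}, {\bf unknown}, and {\bf generic}, respectively. Put $K=\CC(\cG)$. The {\bf slice} of a homogeneous ideal $I\subseteq R$ is the ideal
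\[
I^\flat=\big\langle f|_{\cN=0}:f\in I\big\rangle\subseteq K[\cU].
\]

Fix a term order in the variables $\cU$, and extend it to a block order $\prec'$ with $\cN\gg\cU\gg\cG$. The associated {\bf slice order} $\prec$ compares monomials first by total degree. Among monomials of equal degree, the one of \emph{smaller} degree in $\cN$ is larger. Remaining ties are broken by $\prec'$. This is a term order.

\begin{lemma}
\label{l:slice}
Let $I$ be homogeneous, and put $A=(R/I)\otimes_{\CC[\cG]}K$.
\begin{enumerate}
\item We have $\init_\prec(I)|_{\cN=0,\,\cG=1}=\init(I^\flat)$.
\item Suppose that $A$ is Cohen--Macaulay and that every minimal prime of $\langle\cN\rangle A$ has height $|\cN|$. Then $\init_\prec(I)|_{\cG=1}$ is generated by $\init(I^\flat)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For nonzero $f\in R$, let $f^0$ be the sum of the terms of $f$ of lowest degree in $\cN$. Let $I^0$ be the span of the $f^0$ with $f\in I$. This ideal is graded both by total degree and by degree in $\cN$. Each nonzero bihomogeneous element of $I^0$ is $f^0$ for some homogeneous $f\in I$, and for homogeneous $f$ we have $\init_\prec(f)=\init_{\prec'}(f^0)$. Hence $\init_\prec(I)=\init_{\prec'}(I^0)$.

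Let $I^0_K=I^0K[\cN,\cU]$. The variables $\cG$ form the last block of $\prec'$. So setting $\cG=1$ in the initial monomial of a polynomial gives its initial monomial over $K$. Every element of $I^0_K$ has a nonzero $K$-multiple in $I^0$. Therefore
\begin{equation}
\label{eq:overK}
\init_\prec(I)\big|_{\cG=1}=\init(I^0_K).
\end{equation}
The ideal $I^0_K$ is graded by degree in $\cN$, and its part of degree zero is $I^\flat$. Thus a monomial in $\cU$ lies in $\init(I^0_K)$ exactly when it lies in $\init(I^\flat)$. This proves (1).

For (2), note that $R/I^0$ is the associated graded ring of $R/I$ with respect to $\langle\cN\rangle$. After localizing, $K[\cN,\cU]/I^0_K$ is the associated graded ring of $A$. By hypothesis, $\cN$ is a regular sequence in the localization of $A$ at each prime containing $\cN$. So the surjection
\[
\big(K[\cU]/I^\flat\big)[\cN]\longrightarrow K[\cN,\cU]/I^0_K
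\]
is an isomorphism at every prime of $K[\cU]/I^\flat$, and hence is an isomorphism. (If $I^\flat$ is the unit ideal, both sides are zero.) Thus $I^\flat$ generates $I^0_K$, and (2) follows from \eqref{eq:overK}.
\end{proof}

\section{Windows}
\label{s:window}

\begin{definition}
\label{d:window}
A {\bf window} of {\bf size} $m$ in $w\in S_n$ is a set $P\times Q\subseteq[n]\times[n]$ with $|P|=|Q|=m$ such that
\begin{enumerate}
\item $w(i)>\max Q$ for all $i\in P$,
\item $w^{-1}(j)>\max P$ for all $j\in Q$, and
\item at least three dots $(i,j)$ of $w$ have $i<\min P$ and $j<\min Q$.
\end{enumerate}
\end{definition}

\begin{example}
\label{ex:minors}
The $t\times t$ minors of a generic $n\times n$ matrix generate $I_w$ for
\[
w=1,\dots,t-1,\ \ n+1,\dots,2n-t+1,\ \ t,\dots,n.
\]
If $t\geq4$, then $P=Q=\{t,\dots,n\}$ gives a window of size $n-t+1$.
\end{example}

\begin{lemma}
\label{l:random}
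All but $o(n!)$ permutations in $S_n$ have a window of size $\lceil n/10\rceil$.
\end{lemma}

\begin{proof}
Cut the rows and the columns into three consecutive intervals, each of size $n/3+O(1)$. For uniformly random $w$, the number of dots in each of the nine blocks is hypergeometric, with mean $n/9+O(1)$ and variance $O(n)$. By Chebyshev's inequality, with probability tending to $1$ each block has at least $\lceil n/10\rceil$ dots. Choose $P$ among the rows of the dots in block $(2,3)$, and choose $Q$ among the columns of the dots in block $(3,2)$. Block $(1,1)$ supplies the three remaining dots.
\end{proof}

Fix a window $P\times Q$ in $w$. From the dots of $w$, delete those in the rows $P$, those in the columns $Q$, and three dots as in Definition~\ref{d:window}(3). Let $\Pi$ be the set of dots that remain.

\begin{lemma}
\label{l:window}
Set all variables outside $\Pi\cup(P\times Q)$ to zero, and invert the variables in $\Pi$. Then $I_w$ becomes $I_4(Z_{P,Q})$.
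\end{lemma}

\begin{proof}
Fix $(i,j)$. Let $e$ be the number of deleted dots in $[i]\times[j]$, and let $M$ be the part of $Z_{P,Q}$ in $[i]\times[j]$. No dot of $\Pi$ shares a row or a column with the window. So, up to permuting rows and columns and discarding zero rows and columns, $Z_{[i],[j]}$ becomes the direct sum of $M$ and an invertible diagonal matrix of size $r_w(i,j)-e$. Its minors of size $r_w(i,j)+1$ therefore generate $I_{e+1}(M)$.

If $M$ is empty, this ideal is zero. Otherwise $i\geq\min P$ and $j\geq\min Q$, so $e\geq3$ and $I_{e+1}(M)\subseteq I_4(Z_{P,Q})$. At $(i,j)=(\max P,\max Q)$, conditions (1) and (2) of Definition~\ref{d:window} give $e=3$, and $M=Z_{P,Q}$.
\end{proof}

\section{Von Staudt construction}
\label{s:staudt}

Throughout this section, fix a program of length $s$ computing $f_1,\dots,f_k$, and fix $m\geq3s+6$.

\subsection{Configurations}
A {\bf template} is a triple in which each entry is $0$, $\pm1$, a parameter, or an unknown. A {\bf configuration} consists of templates called {\bf points}, templates called {\bf lines}, and a set of point--line pairs called {\bf incidences}. No parameter or unknown occurs twice. The {\bf equation} of an incidence is the dot product of its two templates.

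We build a configuration one template at a time. The symbol $*$ denotes a new unknown, which we call {\bf auxiliary}. A template comes with one {\bf defining} incidence for each of its auxiliary unknowns. We take these incidences in the order listed. After substituting the values of the earlier auxiliary unknowns, each equation will have the form $\pm y+q$, where $y$ is a new unknown and $q\in\ZZ[\ttt,\xx]$. This assigns a {\bf value} in $\ZZ[\ttt,\xx]$ to $y$.

Each step of the program, with value $v$, will have two lines with values
\[
V_v=(v,-1,0)\qquad\text{and}\qquad H_v=(v,0,-1).
\]
One may picture them as a vertical and a horizontal line in the plane of points $(1,X,Y)$.

Begin with the lines $V_1=(1,-1,0)$ and $L=(0,1,-1)$ and the point $O=(1,0,0)$. Add the point $E=(0,1,*)$ on $L$; its value is $(0,1,1)$.

Either of the lines $V_v$ and $H_v$ yields the other, at the cost of one point and one line. Given $V_v$, add the point $(1,*,*)$ on $V_v$ and $L$, with value $(1,v,v)$, and then the line $(*,0,-1)$ through it, with value $H_v$. Given $H_v$, add the point $(1,*,*)$ on $H_v$ and $L$, and then the line $(*,-1,0)$ through it, with value $V_v$. Use this {\bf conversion} to obtain $H_1$.

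Now go through the steps of the program. For each step, add the templates in the relevant part of the following table, and then apply a conversion.
\[
\begin{array}{l|l|l|l}
\text{step}&\text{template}&\text{incident to}&\text{value}\\ \hline
\text{variable or}&\text{point }(1,v,0)&\text{nothing}&(1,v,0)\\
\text{parameter }v&\text{line }(*,-1,0)&\text{previous point}&V_v\\ \hline
u-v&\text{point }(1,*,*)&V_u,\ H_v&(1,u,v)\\
&\text{line }(*,-1,*)&E,\ \text{previous point}&(u-v,-1,1)\\
&\text{point }(1,*,0)&\text{previous line}&(1,u-v,0)\\
&\text{line }(*,-1,0)&\text{previous point}&V_{u-v}\\ \hline
uv&\text{point }(1,*,*)&V_1,\ H_v&(1,1,v)\\
&\text{line }(0,*,-1)&\text{previous point}&(0,v,-1)\\
&\text{point }(1,*,*)&V_u,\ \text{previous line}&(1,u,uv)\\
&\text{line }(*,0,-1)&\text{previous point}&H_{uv}
\end{array}
\]
Finally, for each output $f_i$, add an incidence between $O$ and $V_{f_i}$. After substituting values, its equation is $f_i$.

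We have used at most $3s+3$ points and at most $3s+3$ lines. Add copies of $(1,0,0)$, with no incidences, until there are exactly $m-3$ points and $m-3$ lines. No step involves a division, so induction on the defining incidences gives the following.

\begin{lemma}
\label{l:config}
The equations of the configuration generate the same ideal as $f_1,\dots,f_k$ together with the differences between the auxiliary unknowns and their values.\qed
\end{lemma}

\subsection{The slice of the $4\times4$ minors}
Write a generic $m\times m$ matrix in block form as
\[
Z=\begin{bmatrix}\Gamma&(b_{lj})\\ (a_{il})&(c_{ij})\end{bmatrix},
\]
where $\Gamma$ is $3\times3$ with diagonal entries $g_0,g_1,g_2$. Index the last $m-3$ rows by the points and the last $m-3$ columns by the lines. The variables $a_{il}$ and $b_{lj}$, for $l\in\{0,1,2\}$, then correspond to the entries of the templates. Partition the variables as follows.
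\begin{itemize}
\item $\cG$ consists of $g_0,g_1,g_2$ and the template entries that are $\pm1$ or parameters.
\item $\cN$ consists of the other entries of $\Gamma$, the template entries that are $0$, and the $c_{ij}$ for which $(i,j)$ is an incidence.
\item $\cY$ consists of the auxiliary unknowns and the remaining $c_{ij}$.
\end{itemize}
The variables left over are the template entries $\xx$. Put $\cU=\cY\sqcup\xx$. The {\bf value} of $c_{ij}\in\cY$ is the dot product of the values of point $i$ and line $j$. Write $q_y\in\ZZ[\ttt,\xx]$ for the value of $y\in\cY$.

\begin{proposition}
\label{p:model}
Set $\cN=0$ and invert $\cG$. After each variable in $\cU$ is rescaled by a signed Laurent monomial in $\cG$, the ideal $I_4(Z)$ becomes
\[
\langle f_1,\dots,f_k\rangle+\langle y-q_y:y\in\cY\rangle\subseteq\CC[\cG^{\pm1}][\cU].
\]
Here the parameters $\ttt$ stand for algebraically independent signed Laurent monomials in $\cG$. Moreover,
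\begin{equation}
\label{eq:count}
|\cN|+|\cG|=6m-9-p+k.
\end{equation}
\end{proposition}

\begin{proof}
The block $\Gamma$ is now diagonal and invertible. Row and column operations show that $I_4(Z)$ is generated by the entries
\[
c_{ij}-\sum_{l=0}^2 a_{il}\,g_l^{-1}\,b_{lj}
\]
of the Schur complement. For units $\rho_i,\gamma_j,\mu_l$, put
\[
a'_{il}=\rho_i\mu_la_{il},\qquad b'_{lj}=\gamma_j\mu_l^{-1}g_l^{-1}b_{lj},\qquad c'_{ij}=\rho_i\gamma_jc_{ij}.
\]
Up to units, the generators are then $c'_{ij}-\sum_l a'_{il}b'_{lj}$.

Take $\mu_0=1$. Choose $\mu_1$ and the scalar $\gamma_j$ of the line $V_1$ so that this line becomes $(1,-1,0)$. Then choose $\mu_2$ and the scalar of $L$ so that $L$ becomes $(0,1,-1)$. Every other template has exactly one entry $\pm1$. Choose its scalar $\rho_i$ or $\gamma_j$ to give that entry its prescribed value. All these scalars are signed Laurent monomials in $\cG$. A parameter in point $i$ becomes $\mu_1a_{i1}/a_{i0}$. The variable $a_{i1}$ occurs in no other such expression, so these expressions are algebraically independent.

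If $(i,j)$ is an incidence, then $c'_{ij}=0$ and the generator is, up to sign, the equation of the incidence. Otherwise, the generator sets $c'_{ij}$ equal to a dot product. The first claim now follows from Lemma~\ref{l:config}.

For \eqref{eq:count}, let $h$ be the number of auxiliary unknowns. The first three rows and columns contain $6m-9$ variables, of which $p+h$ lie in $\cU$. The other variables of $\cN\sqcup\cG$ correspond to the incidences, and there are $h+k$ of these.
\end{proof}

\section{Proofs of the main theorems}
\label{s:proof}

\subsection{Universality}

\begin{proof}[Proof of Theorem~\ref{t:main}]
In case (b), use the partition of Section~\ref{s:staudt}. In case (a), use that partition on the window, put the variables of $\Pi$ in $\cG$, and put all other variables in $\cN$. By Lemma~\ref{l:window}, the description of the ideal in Proposition~\ref{p:model} holds in both cases.

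Order $\cU$ by a block order $\cY\gg\xx$ that restricts to $<$ on $\xx$, and let $\prec$ be an associated slice order. Rescaling variables and extending the ground field do not change initial ideals. So we may take
\[
I^\flat=JK[\cU]+\langle y-q_y:y\in\cY\rangle.
\]
Its initial ideal contains $\langle\cY\rangle+\init_<(J)$. The monomials outside this sum are the standard monomials of $J$. They are linearly independent in $K[\cU]/I^\flat\cong K[\xx]/JK[\xx]$. Hence
\[
\init(I^\flat)=\langle\cY\rangle+\init_<(J),
\]
and the first assertion follows from Lemma~\ref{l:slice}(1).

Now assume that we are in case (b). The ring $A$ of Lemma~\ref{l:slice} is a localization of $\CC[Z]/I_4(Z)$, so it is Cohen--Macaulay. If $J$ is the unit ideal, then $\langle\cN\rangle A$ has no minimal primes and Lemma~\ref{l:slice}(2) applies. If $J$ has height $k$, then $A/\langle\cN\rangle\cong K[\xx]/JK[\xx]$ has pure dimension $p-k$. The ring $A$ is a domain of finite type over $K$, of dimension $6m-9-|\cG|$. By \eqref{eq:count}, each minimal prime of $\langle\cN\rangle A$ has height
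\[
6m-9-|\cG|-(p-k)=|\cN|.
\]
So Lemma~\ref{l:slice}(2) applies again.
\end{proof}

The partition is found from the program in polynomial time. If $<$ is lexicographic, we may take $\prec'$ to be lexicographic. Then $\prec$ is specified by the set $\cN$ and an ordering of the variables.

\subsection{Degrees of Gr\"obner bases}
Theorem~\ref{t:main} already gives Gr\"obner bases of doubly exponential degree for slice orders. To reach reverse lexicographic orders, we pass through syzygies.

\begin{proposition}
\label{p:revlex}
There is a constant $c'>0$ such that the following holds for all large $m$. If $w$ has a window of size $m$, then for some graded reverse lexicographic order, $\init(I_w)$ has a minimal generator of degree at least $2^{2^{c'm}}$.
\end{proposition}

\begin{proof}
The generators of the ideal $J_r$ of Theorem~\ref{t:MM} are computed by a program of length $O(r)$, without parameters, in which every value has degree at most $C$. So we may choose $r=\Omega(m)$ with $3s+6\leq m$. Every $q_y$ has degree at most $e=2C$.

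Partition the variables as in the proof of Theorem~\ref{t:main}. Take any graded reverse lexicographic order in which the variables of $\cN$ are the smallest. Suppose that $\init(I_w)$ is generated in degree at most $d$.

Put $R'=\CC[\cG,\cU]$ and $I'=I_w|_{\cN=0}$. By (G1), the ideal $I'$ has a homogeneous Gr\"obner basis of degree at most $d$. By (G2), there is an exact sequence
\[
(R')^{b}\longrightarrow(R')^{a}\longrightarrow R'\longrightarrow R'/I'\longrightarrow0
\]
whose two matrices have entries of degree at most $2d$ and $d$, respectively. Invert $\cG$. There are no parameters, so by Lemma~\ref{l:window} and Proposition~\ref{p:model} the last term becomes a free $\CC[\cG^{\pm1}]$-module. The sequence therefore stays exact when we set $\cG=1$.

Next change the signs of variables as in Proposition~\ref{p:model}, and substitute $y+q_y$ for each $y\in\cY$. This automorphism of $S=\CC[\cU]$ multiplies degrees by at most $e$. We obtain generators $h_1,\dots,h_a$ of the homogeneous ideal
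\[
\widetilde J=J_rS+\langle\cY\rangle.
\]
They have degree at most $ed$, and their syzygies are generated by vectors with entries of degree at most $2ed$.

Let $F_1,\dots,F_l$ be minimal homogeneous generators of $\widetilde J$. Write $h_i=\sum_jB_{ij}F_j$ with $\deg B_{ij}\leq ed$. After localizing at the origin, the map $B\colon S^a\to S^l$ is surjective by Nakayama's lemma. It then maps the syzygies of the $h_i$ onto the syzygies of the $F_j$. So the latter module is generated, at the origin, by vectors with entries of degree at most $3ed$. This module is graded, so the homogeneous components of these vectors generate it. Hence $\Tor_2^S(S/\widetilde J,\CC)$ vanishes in degrees above $3ed+C$.

The minimal free resolution of $S/\widetilde J$ is that of $\CC[\xx]/J_r$ tensored with the Koszul complex on $\cY$. So $\Tor_2^{\CC[\xx]}(\CC[\xx]/J_r,\CC)$ is a graded summand of $\Tor_2^S(S/\widetilde J,\CC)$. Theorem~\ref{t:MM} now gives $3ed+C\geq2^{2^{r-1}}$.
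\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:degree}]
Part (1) follows from Lemma~\ref{l:random} and Proposition~\ref{p:revlex}. The lower bound in (2) follows from Example~\ref{ex:minors} and Proposition~\ref{p:revlex}, after restricting the order to the variables that occur in the minors. The upper bound is Theorem~\ref{t:MR} with $d=t$, $\nu=n^2$, and $\delta=(t-1)(2n-t+1)=O(n)$.
\end{proof}

The same construction rules out any efficient description of the localizations of these initial ideals. No unproved hypothesis from complexity theory is needed.

\begin{corollary}
\label{c:expspace}
Consider the following problem. The input is a generic square matrix $Z$, a slice order $\prec$ with $\prec'$ lexicographic, and a variable $z$. The question is whether
\[
z\prod_{g\in\cG}g^N\in\init_\prec(I_4(Z))\quad\text{for some }N\geq0.
\]
This problem is $\mathsf{EXPSPACE}$-hard. In particular, it cannot be solved in polynomial space.
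\end{corollary}

\begin{proof}
Mayr and Meyer \cite{MM} proved that it is $\mathsf{EXPSPACE}$-hard to decide whether $f\in J$, where $f$ and the given generators of $J$ are differences of two monomials. Let $J'=J+\langle z-f\rangle$, where $z$ is a new variable. Use a lexicographic order $<$ in which $z$ is smallest.

The ideal $J'$ vanishes at the point where $z=0$ and all other variables equal $1$. The only monomial below $z$ is $1$. So $z\in\init_<(J')$ if and only if $z\in J'$, that is, if and only if $f\in J$. By Theorem~\ref{t:main}, applied to $J'$ in case (b), this is an instance of the stated problem of polynomial size. The last assertion follows from the space hierarchy theorem.
\end{proof}

\subsection{Schubert structure constants}

\begin{proof}[Proof of Theorem~\ref{t:LR}]
Suppose first that $k=p$ and that $\CC(\ttt)[\xx]/J$ has finite dimension. Then the last assertion of Theorem~\ref{t:main} applies. Let $D$ be the set of positions of the variables $\cU$. The variables $\cG$ are units at the prime $\langle\cU\rangle$. So the multiplicity of $\init_\prec(I_4(Z))$ at this prime is the number of standard monomials of $J$, which is $\dim\CC(\ttt)[\xx]/J$. It remains to find a short program of this kind for which the dimension is $c_{u,v}^w$.

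Let $G$ be the adjoint group, with Borel subgroup $B$, maximal torus $T$, and Lie algebra $\mathfrak n^-\oplus\mathfrak t\oplus\mathfrak n$. Put $N=\dim G/B$. We represent $G$ by matrices in a Chevalley basis. For each Weyl group element $\pi$ that we use, choose a reduced word $(i_1,\dots,i_l)$ and put
\[
\beta_\pi(a_1,\dots,a_l)=\exp(a_1e_{i_1})\dot s_{i_1}\cdots\exp(a_le_{i_l})\dot s_{i_l},
\]
where the $e_i$ are the Chevalley generators and the $\dot s_i$ are the standard lifts of the simple reflections. The map $\mathbf a\mapsto\beta_\pi(\mathbf a)B$ is an isomorphism from $\CC^l$ onto the Schubert cell $B\pi B/B$.

Let $\eta\in\mathfrak t$ be the sum of the positive coroots, a regular element. For $\gamma\in G$, let $\Phi(\gamma)\in\CC^N$ be the $\mathfrak n^-$-component of $\Ad(\gamma^{-1})\eta$. Let $\Delta(\gamma)$ be the determinant of the block $\mathfrak n\to\mathfrak n$ of $\Ad(\gamma)$. The map $\Phi$ is the pullback of the vector field of $\eta$ on $G/B$, whose zero scheme is the reduced set of $T$-fixed points. The function $\Delta$ is the highest matrix coefficient for the sum of the positive roots, a regular dominant weight. So it is nonzero exactly over the opposite big cell, whose only $T$-fixed point is $B$. Thus the conditions $\Phi=0$ and $\Delta\neq0$ define the reduced subscheme $B\subset G$.

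Let $w_0$ be the longest element, and put $(\pi_0,\pi_1,\pi_2)=(w,w_0u,w_0v)$. These three lengths sum to $2N$. For $j=1,2$, put
\[
\gamma_j=\beta_{\pi_0}(\mathbf a_0)^{-1}\,\beta_{w_0}(\ttt_j)\,\beta_{\pi_j}(\mathbf a_j).
\]
With parameters $\ttt=(\ttt_1,\ttt_2)$, consider the system
\[
\Phi(\gamma_j)=0,\qquad \xi_j\Delta(\gamma_j)-1=0\qquad(j=1,2).
\]
It has $2N+2$ equations in the $2N+2$ variables $\mathbf a_0,\mathbf a_1,\mathbf a_2,\xi_1,\xi_2$. It defines the intersection of the cell of $\pi_0$ with generic translates of the cells of $\pi_1$ and $\pi_2$. By Kleiman transversality \cite{Kleiman}, this intersection is finite and reduced, and it equals the intersection of the closures of the cells. Its length over $\CC(\ttt)$ is therefore $c_{u,v}^w$.

The matrices $\Ad(\gamma_j^{\pm1})$ are products of $O(N)$ matrices of size $\dim G$, whose entries are integer polynomials of bounded degree with bounded coefficients. Determinants have division-free programs of polynomial length \cite{Berkowitz}. So a program for the system can be written down in time polynomial in the rank.
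\end{proof}

\section{Future directions}
\label{s:future}

For minors of a fixed size, only the $3\times3$ case remains. Our construction needs points and lines in a plane, so it does not apply to matrices of rank $2$. We do not know whether universal Gr\"obner bases for $3\times3$ minors have doubly exponential degree.

For a typical $w\in S_n$, Theorems~\ref{t:degree} and~\ref{t:MR} place the largest degree in a reduced Gr\"obner basis between $2^{2^{\Omega(n)}}$ and $2^{2^{O(n^2)}}$. Our argument uses a single rank condition of $w$. Using many at once might close this gap.

The case closest to \cite{HPW} is that of diagonal orders. There the components are conjectured to be independent of the order, while the scheme structure is known to depend on it. Can the embedded components of diagonal degenerations be complicated enough to force Gr\"obner bases of doubly exponential degree?

Finally, the multiplicities of the components sum to the degree of $X_w$, which is only singly exponential. So Theorem~\ref{t:degree} and Corollary~\ref{c:expspace} do not exclude a positive rule for these multiplicities that is valid for all term orders. By the proof of Theorem~\ref{t:LR}, such a rule would have to count, with multiplicity, the solutions of every square system of integer polynomials that has finitely many.

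\end{document}
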